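\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{thmA}{Theorem \ref{thm:generic}}
\newtheorem*{thmB}{Theorem \ref{thm:hypersurface}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
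\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\exd}{\mathrm{d}}
\newcommand{\ov}{\overline}
\newcommand{\wt}{\widetilde}

\begin{document}

\title[Holomorphic nondegeneracy in projective space]{Compact real hypersurfaces in projective space and holomorphic nondegeneracy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Motivated by the nonexistence of Levi-flat hypersurfaces in $\CP^n$, $n\geq3$, we ask whether a holomorphic foliation of arbitrary codimension can leave a compact real hypersurface of $\CP^n$ invariant. We show that in the real analytic category it cannot: for $n\geq 3$, every compact real analytic hypersurface of $\CP^n$ is \emph{holomorphically nondegenerate}. For foliations of codimension one this is a theorem of Lins Neto. No assumption is made on the rank or signature of the Levi form, or on the singularities of the foliation.

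More generally, we prove that every compact real analytic generic submanifold of $\CP^n$ which is everywhere of finite type is holomorphically nondegenerate. The proof shows that the infinitesimal symmetries transverse to a degeneracy foliation continue across its singularities and have no monodromy. This forces generic leaves to grow polynomially, whereas positivity of the normal bundle forces exponential growth.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A real analytic CR submanifold $M$ of a complex manifold is \emph{holomorphically degenerate} if a germ of a holomorphic vector field of type $(1,0)$, not identically zero on $M$, is tangent to it. Near a generic point such an $M$ is a product $M'\times\CC^\ell$ with $\ell\geq1$ and $M'$ finitely nondegenerate \cite{Fre,BER}. Among hypersurfaces, the holomorphically degenerate ones are exactly those with infinite-dimensional local symmetry algebras \cite{Sta}, and the Levi-flat ones form the extreme case in which $M'$ is a real curve.

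A compact real analytic subset of $\CC^n$ contains no germ of a complex curve \cite{DF}, so holomorphic degeneracy does not occur there. In $\CP^n$ this argument is not available. Already the hyperquadric $|z_0|^2+|z_1|^2=|z_2|^2+|z_3|^2$ in $\CP^3$ is covered by projective lines. One is thus led to the following problem.
\begin{quote}
\emph{Can a compact real analytic hypersurface of $\CP^n$ be holomorphically degenerate? In particular, can it be invariant under a singular holomorphic foliation?}
\end{quote}

For foliations of codimension one this is the problem of Levi-flat hypersurfaces. Lins Neto \cite{LN} proved that there are no real analytic ones for $n\geq3$, and Siu \cite{Siu} proved the same for smooth ones. We refer to \cite{ShaS} for a survey and for the case $n=2$, to which we add nothing. Ni and Wolfson \cite{NW} obtained Lefschetz theorems for Levi degenerate CR submanifolds and excluded real analytic Levi-flat submanifolds of large dimension. Brinkschulte \cite{Bri} considered foliations of codimension $k$ with Griffiths positive normal bundle and leaves of dimension at least two, and excluded compact invariant complete intersections of $k$ real hypersurfaces.

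The manifolds excluded in these works are all Levi-flat, that is, the leaves fill their complex tangent spaces. This is no longer so for a hypersurface invariant under a foliation of codimension at least two, such as a foliation by curves of $\CP^3$, and we know of no earlier solution in that setting. What replaces flatness in our approach is the CR structure transverse to the leaves. It has a finite-dimensional symmetry algebra, and we use this algebra to control the holonomy.

\subsection{Outline and main results}

In \S\ref{sec:degenerate} we study a compact holomorphically degenerate generic submanifold $M\subset\CP^n$. After defining its degeneracy foliation in \S\ref{sec:plaques}, we show in \S\ref{sec:exponential} that all leaves grow at least exponentially, Proposition \ref{prop:exponential}. In \S\ref{sec:extension} we show that local systems of meromorphic functions along $M$ have no monodromy, Proposition \ref{prop:monodromy}.

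In \S\ref{sec:symmetries} we assume that $M$ is of finite type and turn to the symmetries of the local factors $M'$. These factors exist only on a dense open subset of $M$. Nevertheless, we prove in \S\ref{sec:continuation} that their symmetries form a local system on all of $M$, Proposition \ref{prop:continuation}. It is constant, and so defines a single Lie algebra $\fg$, which is described in \S\ref{sec:algebra}. In \S\ref{sec:integrals} we construct meromorphic first integrals whose level sets are, modulo the leaves, tangent to the center of $\fg$.

In \S\ref{sec:polynomial} we deduce that generic leaves grow polynomially. The two growth estimates are incompatible, which gives the following.

\begin{thmA}
A compact real analytic generic submanifold of $\CP^n$ of positive codimension which is of finite type at every point is holomorphically nondegenerate.
\end{thmA}

In \S\ref{sec:hypersurfaces} we observe that a compact real analytic hypersurface of $\CP^n$ is either Levi-flat or everywhere of finite type. Together with Lins Neto's theorem, this solves the problem above for $n\geq 3$.

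\begin{thmB}
For $n\geq3$, every compact real analytic hypersurface $M\subset\CP^n$ is holomorphically nondegenerate. In particular, $M$ is not invariant under any singular holomorphic foliation of positive dimension.
\end{thmB}

Consequently, such hypersurfaces are finitely nondegenerate on a dense open set and have finite-dimensional symmetry algebras at every point, Corollary \ref{cor:finite}. Lastly, \S\ref{sec:examples} contains examples showing that smoothness, genericity and the choice of ambient space all matter.

Several steps adapt known ideas. Extending meromorphic objects to $\CP^n$ through the solution of the Levi problem is part of Lins Neto's proof. Proposition \ref{prop:continuation} is an analogue of Nomizu's extension theorem for Killing fields \cite{Nom}; related continuation theorems for CR maps are in \cite{Sha,KS}. The construction of first integrals follows Gromov's treatment of rigid geometric structures \cite{Gro}. The passage from trivial monodromy to an abelian transverse structure is modeled on Riemannian foliations of simply connected manifolds \cite{Ghy,Mol}, and the use of Stokes' theorem to estimate growth goes back to Plante \cite{Pla}.

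\subsection{Conventions}\label{sec:conventions}

We write $X=\CP^n$, $n\geq2$, and let $\omega$ be the Fubini--Study form representing $c_1(\mathcal O(1))$. Throughout, $M\subset X$ is a compact connected real analytic submanifold without boundary, of real codimension $q\geq1$, which is \emph{generic}, i.e. $TM+JTM=TX|_M$. It is of \emph{finite type} at $p$ if sections of $T^{1,0}M\oplus T^{0,1}M$ and their iterated brackets span $\CC T_pM$. Open subsets of $M$ are uniqueness sets for holomorphic functions. Our reference for CR geometry is \cite{BER}.

We fix a real algebraic embedding of $X$ in a Euclidean space. \emph{Definable} means definable in the Pfaffian closure of $\RR_{\mathrm{an}}$, which is o-minimal \cite{Spe}. Subanalytic subsets of compact real analytic manifolds are definable. We use the following facts, for which see \cite{vdD,Spe,YC}.
\begin{enumerate}
\item[(D1)] A definable set has a finite partition into $C^2$ cells, compatible with any finite collection of definable sets. A countable definable set is finite.
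\item[(D2)] The members of a definable family have a bounded number of connected components. These components form a definable family and are connected by piecewise $C^1$ paths.
\item[(D3)] The members of a definable family of $k$-dimensional subsets of a bounded set have uniformly bounded $k$-dimensional volume.
\item[(D4)] A primitive of a closed definable $C^1$ one-form on a $C^2$ cell is definable. Indeed, its graph is a Rolle leaf.
\end{enumerate}

\section{Holomorphically degenerate submanifolds of projective space}\label{sec:degenerate}

In this section we introduce the degeneracy foliation and derive the two consequences of projective geometry that we need. Finite type is not assumed here.

\subsection{The degeneracy foliation and its plaques}\label{sec:plaques}

Let $\cM\subset X\times\ov X$ be the complexification of $M$, regarded as a germ along $M$. Locally it is given by $\rho(Z,\zeta)=0$, where $\rho(Z,\ov Z)$ is an $\RR^q$-valued defining function of $M$. The projections of $\cM$ to $\ov X$ and to $X$ are submersions. Their vertical bundles $\cH$ and $\ov\cH$ restrict on $M$ to $T^{1,0}M$ and $T^{0,1}M$.

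Let $\cN$ be the normal bundle of $\cM$ in $X\times\ov X$. A vector field $Y$ on $X$, or on $\ov X$, is also a vector field on the product, and we denote its class in $\cN$ by $\sigma(Y)$. In the trivialization given by a defining function $\rho$ one has $\sigma(Y)=Y\rho|_{\cM}$. This makes sense for holomorphic, meromorphic and formal vector fields. Thus $M$ is holomorphically degenerate if and only if $\sigma(Y)=0$ for a nonzero germ $Y$ of a holomorphic vector field on $X$.

In suitable coordinates centered at a point of $M$, with $\zeta=(\chi,\tau)\in\CC^{n-q}\times\CC^q$, the manifold $\cM$ is a graph
\begin{equation}\label{eq:graph}
\tau=\Theta(Z,\chi)=\sum_\nu\Theta_\nu(Z)\chi^\nu .
\end{equation}
Then $(Z,\chi)$ are coordinates on $\cM$, the fields $\partial_{\chi_k}$ span $\ov\cH$, and for the defining function $\Theta-\tau$ and a vector field $Y$ on $X$ one has
\begin{equation}\label{eq:sigma}
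\sigma(Y)=\sum_\nu (Y\Theta_\nu)\chi^\nu .
\end{equation}
For $p\in M$ let $F_p\subset T^{1,0}_pX$ be the common kernel of the $\exd\Theta_\nu$. It consists of the vectors whose class in $\cN$ vanishes along the fiber of $\cM\to X$ over $p$, so it does not depend on the chart. Since $M$ is connected, the generic rank $m$ of the collection $(\exd\Theta_\nu)$ is the same in all charts. Put
\[
\ell=n-m,\qquad M^*=\{p\in M\mid \dim F_p=\ell\}.
\]
The set $M^*$ is open and dense. By \eqref{eq:sigma} and Cramer's rule, $M$ is holomorphically degenerate if and only if $\ell\geq1$. The next lemma is the classical straightening, cf. \cite{Fre,BER}.

\begin{lemma}\label{lem:product}
Near $p\in M^*$ there are holomorphic coordinates $(Z',t)\in\CC^m\times\CC^\ell$ in which $M=M'\times\CC^\ell$ and $F$ is spanned by the $\partial_{t_j}$. Let $Y$ be a meromorphic or formal vector field on $X$ at $p$. Then $\sigma(Y)=0$ if and only if the $Z'$-components of $Y$ vanish. If $\sigma(Y)$ is holomorphic, then so are these components.
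\end{lemma}

\begin{proof}
Center \eqref{eq:graph} at $p$, and take for $Z'$ a set of $m$ components of the $\Theta_\nu$ with independent differentials at $p$. All $\Theta_\nu$ are then functions of $Z'$. Hence the $\partial_{t_j}$, and therefore their conjugates, are tangent to $M$. By \eqref{eq:sigma}, the $Z'$-components of $Y$ occur among the Taylor coefficients of $\sigma(Y)$ with respect to $\chi$, which gives the remaining claims.
\end{proof}

We call these \emph{product coordinates}, and always use them with a defining function independent of $t$ and $\bar t$. The lemma shows that $F$ defines a foliation of $M^*$ by complex $\ell$-manifolds, the \emph{degeneracy foliation}.

Cover $M$ by finitely many coordinate balls $U_i\subset X$, each relatively compact in the domain of a representation \eqref{eq:graph}. Let $U_i^*\subset U_i$ be the set where $(\exd\Theta_\nu)$ has rank $m$. By Noetherianity, finitely many $\Theta_\nu$ form a holomorphic map $f_i$, defined near $\ov{U_i}$, whose rank on $U_i$ equals $m$ exactly on $U_i^*$.

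\begin{definition}
A \emph{plaque} of $U_i$ is a connected component of a fiber of $f_i|_{U_i^*}$ which meets $M$. Plaques of different $U_i$ are regarded as distinct. Two plaques are \emph{adjacent} if they intersect. Given a plaque $P_0$, we write $\cP_R$ for the set of plaques at distance at most $R$ from $P_0$ in the adjacency graph.
\end{definition}

By Lemma \ref{lem:product}, the intersection of a plaque with $M$ is open and closed in the plaque. So the plaques of $U_i$ are precisely the connected components of the sets $L\cap U_i$, where $L$ is a leaf with its manifold topology. Although they may approach $M\setminus M^*$, they behave well under integration.

\begin{lemma}\label{lem:plaques}
Let $\ell\geq 1$. The volumes $\int_P\omega^\ell$ of the plaques are uniformly bounded. If $P$ is a plaque of $U_i$ and $\gamma$ is a smooth $(2\ell-1)$-form with compact support in $U_i$, then $\int_P\exd\gamma=0$.
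\end{lemma}

\begin{proof}
The first claim is (D3). For the second, the fiber of $f_i|_{U_i}$ containing $P$ is smooth along $U_i^*$, and $U_i\setminus U_i^*$ is analytic. Hence $P=V\cap U_i^*$ for an irreducible component $V$ of this fiber, and $V\setminus P$ has lower dimension. By Lelong's theorem, integration over $V$ is a closed current.
\end{proof}

\subsection{Positivity and exponential growth}\label{sec:exponential}

Consider the complex vector bundle $E=T^{1,0}X|_M/T^{1,0}M$ of rank $q$. Since $M$ is generic, $E$ is the complexification of the real bundle $TM/(TM\cap JTM)$. Therefore
\begin{equation}\label{eq:c1}
c_1(E)=0\quad\text{in }H^2(M,\RR).
\end{equation}

\begin{lemma}\label{lem:exact}
There is a smooth real $1$-form $\beta$ on $X$ such that, on every leaf, $\exd\beta$ restricts to a $(1,1)$-form with $\exd\beta\geq\omega$.
\end{lemma}

\begin{proof}
The Euler sequence exhibits $E\otimes\mathcal O(-1)$ as a quotient of the trivial bundle $\CC^{n+1}$. Thus $E\otimes\mathcal O(-1)=G^*Q$, where $G$ is a smooth map from $M$ to the Grassmannian of rank $q$ quotients of $\CC^{n+1}$ and $Q$ is the universal quotient. Let $\omega'$ be a K\"ahler form representing $c_1(Q)$. By \eqref{eq:c1}, there is a $1$-form $\beta$ on $M$ with $\exd\beta=q\omega+G^*\omega'$. Extend it smoothly to $X$. In product coordinates the subspace $T^{1,0}M\subset T^{1,0}X$ does not depend on $t$. So $G$ is holomorphic on each leaf, and $G^*\omega'\geq0$ there.
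\end{proof}

\begin{proposition}\label{prop:exponential}
Let $\ell\geq1$. For every plaque $P_0$ there are $c,\varepsilon>0$ such that $\#\cP_R\geq c\,e^{\varepsilon R}$ for all $R$.
\end{proposition}

\begin{proof}
We may assume that every $\cP_R$ is finite. Let $L$ be the leaf containing $P_0$. Choose smooth functions $\psi_i\geq0$ with compact support in $U_i$ and $\sum\psi_i=1$ on $M$. Writing $i(P)$ for the index of a plaque, define
\[
\phi_R=\sum_{P\in\cP_R}\psi_{i(P)}\mathbf 1_P,\qquad a(R)=\int_L\phi_R\,\omega^\ell .
\]
The functions $\phi_R\colon L\to[0,1]$ are smooth, increase with $R$, and have gradients bounded independently of $R$. By Lemma \ref{lem:exact}, and by Lemma \ref{lem:plaques} applied to the forms $\psi_i\,\beta\wedge\omega^{\ell-1}$,
\[
a(R)\leq\int_L\phi_R\,\exd\beta\wedge\omega^{\ell-1}
=-\int_L\exd\phi_R\wedge\beta\wedge\omega^{\ell-1}
\leq C\int_{\{\exd\phi_R\neq0\}}\omega^\ell ,
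\]
where $C>0$ does not depend on $R$.

If $\exd\phi_R(x)\neq0$, then $0<\phi_R(x)<1$, so some plaques through $x$ belong to $\cP_R$ and some do not. As they are mutually adjacent, all of them are at distance $R$ or $R+1$ from $P_0$. Hence $\phi_{R+1}(x)-\phi_{R-1}(x)=1$. It follows that
\[
a(R-1)\leq a(R)\leq C\big(a(R+1)-a(R-1)\big).
\]
Since $\phi_1=1$ on $P_0$, we have $a(1)>0$, so $a(R)$ grows at least exponentially. By Lemma \ref{lem:plaques}, $a(R)$ is at most a constant times $\#\cP_R$.
\end{proof}

\subsection{Meromorphic extension and local systems}\label{sec:extension}

We use the theorem of Fujita and Takeuchi \cite{Fuj,Tak} that a connected, locally pseudoconvex, unramified Riemann domain over $\CP^n$ is either $\CP^n$ or Stein.

\begin{lemma}\label{lem:rational}
Let $\ell\geq1$. Then $M$ meets every algebraic hypersurface of $X$, and every meromorphic function on a connected neighborhood of $M$ is rational.
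\end{lemma}

\begin{proof}
We claim that no smooth function $u$ near $M$ is strictly plurisubharmonic. Let $p$ maximize $u|_M$. There is $\lambda\in\RR^q$ such that $u-\lambda\cdot\rho$ is critical at $p$, and its real Hessian is nonpositive on $T_pM$. Take a limit $v\in T_p^{1,0}M$ of unit vectors in $F_{p_j}$, where $p_j\in M^*$ tend to $p$. These vectors are tangent to complex curves in $M$, so $\partial\ov\partial\rho(v,\bar v)=0$. Thus $\partial\ov\partial u(v,\bar v)\leq0$, proving the claim.

The first statement follows because complements of algebraic hypersurfaces are Stein. For the second, the domain of existence of the function is a Riemann domain over $X$ containing a neighborhood of $M$. It is locally pseudoconvex by Levi's extension theorem, and not Stein by the claim. So it is $X$.
\end{proof}

\begin{proposition}\label{prop:monodromy}
Let $\ell\geq1$, and let $\cV$ be a locally constant sheaf of finite-dimensional complex vector spaces on $M$ which is a subsheaf of the sheaf of germs of meromorphic functions on $X$. Then $\cV$ is constant.
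\end{proposition}

\begin{proof}
Let $g_1,\dots,g_e$ be a local basis of $\cV$, and let $\partial_1,\dots,\partial_n$ be the coordinate vector fields of an affine chart, which are holomorphic on $X$. The Taylor series of the $g_j$ at a generic point are linearly independent. So there are multi-indices $\nu_1=0,\nu_2,\dots,\nu_e$ such that $W=(\partial^{\nu_i}g_j)$ has $\det W\not\equiv0$. A change of basis multiplies $W$ on the right by a constant invertible matrix. Hence the same multi-indices work along all of $M$, and $\Omega=\exd W\,W^{-1}$ is a single-valued meromorphic matrix of $1$-forms near $M$. By Lemma \ref{lem:rational} it is rational.

Let $D$ be the polar set of $\Omega$. The system $\exd W=\Omega W$ is integrable on $X\setminus D$. By Lemma \ref{lem:rational}, each irreducible component of $D$ passes through a point of $M$. On a ball around this point the system has a single-valued meromorphic fundamental solution. So some meridian of that component, and hence every one, has trivial monodromy. Since $X$ is simply connected, meridians normally generate $\pi_1(X\setminus D)$. Therefore there is a single-valued fundamental solution on $X\setminus D$.

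The complement of $D$ in a ball is connected. So near each point of $M$ this solution equals a local matrix $W$ times a constant invertible matrix, and its first row is a global basis of $\cV$.
\end{proof}

\section{Transverse symmetries and first integrals}\label{sec:symmetries}

In this section $M$ is of finite type at every point. We show that the symmetries of the local factors $M'$ are globally defined, and use them to produce first integrals of the degeneracy foliation.

\subsection{Continuation across degenerate points}\label{sec:continuation}

A symmetry of $M'$ determines a vector field on $X$ only modulo $F$, and it may acquire poles outside $M^*$. Both difficulties disappear if one records the vector field by its class in $\cN$.

\begin{definition}
A \emph{transverse symmetry} at $x\in M$ is a germ $s$ of a holomorphic section of $\cN$ such that
\begin{equation}\label{eq:symmetry}
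s=\sigma(Y)=-\sigma(\wt Y)
\end{equation}
for some germs of meromorphic vector fields $Y$ on $X$ and $\wt Y$ on $\ov X$. We denote by $\cS$ the sheaf of transverse symmetries on $M$.
\end{definition}

Equation \eqref{eq:symmetry} says that $Y+\wt Y$ is tangent to $\cM$.

In the next proof we use two facts about a coherent module $\cE$ over the sheaf $\cD$ of holomorphic differential operators, see \cite{Kas,Gab}. First, the ideal of functions vanishing on its characteristic variety is closed under the Poisson bracket. Second, if this variety lies in the zero section, then $\cE$ is a vector bundle with a flat connection. In that case its solutions form a local system of finite rank, and every formal solution converges.

\begin{proposition}\label{prop:continuation}
The sheaf $\cS$ is locally constant of finite rank on $M$. Moreover, for $x$ in a dense open subset of $M$, every formal section $s$ of $\cN$ at $x$ which satisfies \eqref{eq:symmetry} with formal vector fields $Y,\wt Y$ converges and belongs to $\cS_x$.
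\end{proposition}

\begin{proof}
Let $B\subset\cM$ be a small ball around a point of $M$, on which \eqref{eq:graph} holds and $\cH\oplus\ov\cH$ is bracket generating.

\emph{The linear system.} Number the coordinates so that $e_j=\partial\Theta/\partial Z_j$, $1\leq j\leq m$, are a basis of the span of all $\partial\Theta/\partial Z_j$ over the meromorphic functions of $Z$. By the definition of $m$, there are operators $\delta_1,\dots,\delta_m$, each of which applies some $\partial_\chi^\nu$ to one component of a $\CC^q$-valued function, such that $\Delta=\det(\delta_ie_j)\not\equiv0$. Define differential operators $\Lambda_j$ by
\[
\delta_is=\sum_{j=1}^m(\Lambda_js)\,\delta_ie_j,\qquad 1\leq i\leq m .
\]
Their coefficients are meromorphic on $B$ and holomorphic where $\Delta\neq0$.

If $s=\sum y_j(Z)e_j$, then $y_j=\Lambda_js$. In particular, the coefficients expressing the remaining $\partial\Theta/\partial Z_l$ through the $e_j$ are holomorphic where $\Delta\neq0$. At such a point, therefore, a holomorphic (or formal) $s$ equals $\sigma(Y)$ for a holomorphic (or formal) vector field $Y$ on $X$ if and only if
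\begin{equation}\label{eq:system}
s=\sum_j(\Lambda_js)\,e_j,\qquad \partial_{\chi_k}\Lambda_js=0\quad\text{for all }j,k .
\end{equation}
Exchanging the roles of $X$ and $\ov X$ gives a second system, with determinant $\wt\Delta$, which expresses $s=-\sigma(\wt Y)$. Put $T=\{\Delta\wt\Delta=0\}$, and let $\cE$ be the coherent $\cD$-module on $B\setminus T$ defined by the two systems together.

\emph{Finite rank.} By \eqref{eq:system}, $\cE$ is generated by the classes of the $\Lambda_j$, and these are annihilated by the $\partial_{\chi_k}$. So its characteristic variety lies in the annihilator of $\ov\cH$. By the second system it also lies in the annihilator of $\cH$. By closure under Poisson brackets it annihilates all iterated brackets of sections of $\cH\oplus\ov\cH$, so it lies in the zero section. Hence the solutions form a local system of finite rank on $B\setminus T$, and formal solutions at points of $B\setminus T$ converge.

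\emph{Extension across $T$.} Let $T'\subset T$ be the analytic set of points at which the reduced hypersurface $T$ is singular or $\cH\oplus\ov\cH$ is tangent to it. By bracket generation, $T'$ contains no component of $T$. So it has codimension at least two in $B$.

Let $x\in T\setminus T'$. By symmetry we may assume that some $\partial_{\chi_k}$ is transverse to $T$ at $x$. Choose a nearby point $x'\notin T$ on the $\chi_k$-line through $x$. Each solution at $x'$ has the form $\sum y_j(Z)e_j(Z,\chi)$, with $y_j$ holomorphic near $Z(x')=Z(x)$. This formula extends a basis of solutions holomorphically to a connected neighborhood $V$ of the segment from $x'$ to $x$. As $V\setminus T$ is connected, the extensions are a basis of solutions throughout $V\setminus T$.

Thus the solutions extend to a local system of holomorphic sections of $\cN$ on $B\setminus T'$. This set is simply connected, so they are single-valued. By Riemann's second extension theorem they extend to $B$, where they form a finite-dimensional space $S_B$.

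For $s\in S_B$, the functions $\Lambda_js$ are meromorphic on $B$ and independent of $\chi$, so locally they are meromorphic functions of $Z$. The same applies to the second system. Hence the germ of $s$ at any point of $M\cap B$ belongs to $\cS$. Conversely, a germ in $\cS$ solves both systems at generic nearby points, so it is the germ of an element of $S_B$. This proves both statements.
\end{proof}

\subsection{The transverse symmetry algebra}\label{sec:algebra}

From now until the end of \S\ref{sec:polynomial} we also assume $\ell\geq1$.

\begin{corollary}\label{cor:constant}
The sheaf $\cS$ is constant.
\end{corollary}

\begin{proof}
Choose global holomorphic vector fields $V_1,\dots,V_m$ on $X$ which are independent modulo $F$ at one point of $M^*$. By analytic continuation they are so at generic points of $M$. Every $s\in\cS_x$ can then be written uniquely as $\sum y_j\sigma(V_j)$ with germs $y_j$ of meromorphic functions on $X$. By Proposition \ref{prop:continuation}, the complex span of all these germs defines a locally constant sheaf of finite rank. By Proposition \ref{prop:monodromy}, each $y_j$ continues to a single-valued meromorphic function near $M$. So $s$ has no monodromy.
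\end{proof}

Let $\fg=\Gamma(M,\cS)$. The proof shows that each $s\in\fg$ equals $\sigma(Y_s)$ for a meromorphic vector field $Y_s$ defined near all of $M$. By conjugation the same holds for $\wt Y_s$.

Take product coordinates at $p\in M^*$, and let $(\zeta',\bar t)$ be the conjugate coordinates on $\ov X$. The first equality in \eqref{eq:symmetry} shows that $s$ does not depend on $\bar t$, and the second that it does not depend on $t$. By Lemma \ref{lem:product}, the $Z'$-part $Y_s'$ of $Y_s$ is holomorphic, is determined by $s$, and does not depend on $t$. The same holds for $\wt Y_s'$. Thus
\[
\xi_s=Y'_s(Z')+\wt Y'_s(\zeta')
\]
is a holomorphic vector field tangent to the complexification of $M'$. By Corollary \ref{cor:constant}, every germ at $p$ of a tangent vector field of this form is $\xi_s$ for a unique $s\in\fg$.

This makes $\fg$ a Lie algebra, isomorphic to the complexified symmetry algebra of $M'$ at $p$. Its bracket is $[s_1,s_2]=\sigma([Y_{s_1},Y_{s_2}])$, so by analytic continuation it does not depend on $p$. We denote the center of $\fg$ by $\fz$. Intrinsically, $\xi_s$ is a real analytic section of $\CC TM/(F\oplus\ov F)$ over $M^*$. It is definable, being continuous and represented on a dense open set by the meromorphic field $Y_s+\wt Y_s$.

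\subsection{First integrals}\label{sec:integrals}

Since the elements of $\fg$ are globally defined, we may regard them as part of the transverse geometric structure. The symmetries of this enriched structure are the elements of $\fz$. The next proposition says that its differential invariants cut out nothing larger.

\begin{proposition}\label{prop:integrals}
There is a finite tuple $I$ of meromorphic functions on $\cM$, real on $M$ and annihilated by $F\oplus\ov F$, such that for $x$ in a dense subset of $M^*$
\begin{equation}\label{eq:kernel}
\ker\exd I_x\,/\,(F_x\oplus\ov F_x)\subset\{\xi_s(x)\mid s\in\fz\}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Construction.} Fix a basis $s_1,\dots,s_e$ of $\fg$, possibly empty. Near a point of $M$ choose coordinates $Z$ and $\zeta$, a defining function $\rho$, and holomorphic $\CC^q$-valued functions $\hat s_j(Z,\zeta)$ which represent the $s_j$ on $\cM$. For $x\in\cM$ and $k\geq1$, let $J_k(x)$ be the tuple of Taylor polynomials of degree $k$ of $(\rho,\hat s_1,\dots,\hat s_e)$ at $x$, translated to the origin. It lies in a fixed finite-dimensional vector space. On this space acts the connected linear algebraic group $G_k$ of transformations
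\[
(r,r_1,\dots,r_e)\mapsto(ur,\ ur_1+u_1r,\ \dots,\ ur_e+u_er)\circ(\varphi,\wt\varphi).
\]
Here $\varphi(Z)$ and $\wt\varphi(\zeta)$ are $k$-jets of biholomorphisms fixing the origin, and $u,u_j$ are $k$-jets of $q\times q$ matrix functions, with $u$ invertible. The orbit $G_kJ_k(x)$ does not depend on our choices.

Let $A_k$ be the Zariski closure of $\bigcup_{x\in M}G_kJ_k(x)$. A polynomial which vanishes on the orbits for $x$ in a nonempty open subset of $M$ vanishes on all of them, by analytic continuation. As $G_k$ is connected, it follows that $A_k$ is irreducible. By Rosenlicht's theorem \cite{Ros}, there are a dense invariant Zariski open set $A_k^0\subset A_k$ and a finite tuple $R_k$ of invariant regular functions on $A_k^0$ which separates its orbits. The set of $x\in M$ with $J_k(x)\in A_k^0$ is open and dense, and $I^{(k)}=R_k\circ J_k$ is a tuple of globally defined meromorphic functions on $\cM$.

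In product coordinates, with $\hat s_j=Y'_{s_j}\rho$, the map $J_k$ does not depend on $t$ or $\bar t$. So $F\oplus\ov F$ annihilates $I^{(k)}$. Among the real and imaginary parts of the components of all $I^{(k)}$, choose a finite tuple $I$ whose differentials span those of all the others over the field of meromorphic functions.

\emph{The kernel.} By Baire's theorem, there is a dense set of points $x\in M^*$ at which $I$ is holomorphic, the second statement of Proposition \ref{prop:continuation} holds, and, for every $k$,
\[
J_k(x)\in A_k^0,\qquad I^{(k)}\text{ has constant rank near }x,\qquad\ker\exd I_x\subset\ker\exd I^{(k)}_x .
\]
Fix such an $x$, use product coordinates there with $\hat s_j=Y'_{s_j}\rho$, and let $v\in\ker\exd I_x\subset T_x\cM$.

For each $k$, the vector $v$ is tangent to a curve on which $I^{(k)}$ is constant. The map $J_k$ sends this curve into one orbit. So $\exd J_k(v)$, which is the $k$-jet of the derivative of $(\rho,\hat s_1,\dots,\hat s_e)$ along the constant field $v$, is tangent to that orbit. This means that there are a vector field $\eta=Y(Z)+\wt Y(\zeta)$ and matrix functions $u,u_j$ such that
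\begin{equation}\label{eq:formal}
\eta(x)=v,\qquad\eta\rho=u\rho,\qquad\eta\hat s_j=u\hat s_j+u_j\rho
\end{equation}
up to terms of order $k+1$ at $x$. The $k$-jets of such $(\eta,u,u_j)$ form a nonempty finite-dimensional affine space. An inverse system of such spaces satisfies the Mittag-Leffler condition and has nonempty limit. So \eqref{eq:formal} has an exact formal solution.

For this solution, $s=\sigma(Y)=-\sigma(\wt Y)$ belongs to $\fg$ by Proposition \ref{prop:continuation} and Corollary \ref{cor:constant}. By Lemma \ref{lem:product}, $Y-Y_s'$ has only $t$-components, and similarly for $\wt Y$. Hence $v\equiv\xi_s(x)$ modulo $F_x\oplus\ov F_x$. Finally,
\[
[Y,Y'_{s_j}]\rho=[\eta,Y'_{s_j}]\rho=\eta\hat s_j-Y'_{s_j}(u\rho)=(u_j-Y'_{s_j}u)\rho ,
\]
which vanishes on $\cM$. The $Z'$-part of $[Y,Y'_{s_j}]$ is $[Y_s',Y'_{s_j}]$. Thus $[s,s_j]=0$ for all $j$, that is, $s\in\fz$.
\end{proof}

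\begin{corollary}\label{cor:closed}
There are a nonempty definable real analytic submanifold $O\subset M^*$ which is a union of leaves, an integer $r\geq0$, and a definable real analytic closed $\CC^r$-valued $1$-form $\alpha$ on $O$ whose kernel is the tangent bundle of the leaves.
\end{corollary}

\begin{proof}
Let $r$ be the generic dimension of the right side of \eqref{eq:kernel}. Choose $r$ elements of $\fz$ whose fields $\xi_1,\dots,\xi_r$ are generically independent. Let $M^0\subset M^*$ be the set of points where $I$ is holomorphic, $\exd I$ has its generic rank, and the $\xi_i$ are independent. It is open, dense and definable. It is also a union of leaves, because $I$ and the $\xi_i$ do not depend on $t,\bar t$ in product coordinates. By \eqref{eq:kernel} and continuity, $\ker\exd I/(F\oplus\ov F)$ lies in the span of the $\xi_i$ everywhere on $M^0$.

Let $O$ be any nonempty level set of $I|_{M^0}$. Define $\alpha=(\alpha^1,\dots,\alpha^r)$ by
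\[
w\equiv\sum_i\alpha^i(w)\,\xi_i\pmod{F\oplus\ov F},\qquad w\in TO .
\]
This form is definable and real analytic, and it has the stated kernel. In product coordinates the $\xi_i$ commute with each other and with the $\partial_{t_j}$ and $\partial_{\bar t_j}$. For vector fields $w_1,w_2$ on $O$ we therefore have
\[
[w_1,w_2]\equiv\sum_i\big(w_1\alpha^i(w_2)-w_2\alpha^i(w_1)\big)\xi_i\pmod{F\oplus\ov F},
\]
which says that $\exd\alpha=0$.
\end{proof}

\section{Growth of leaves and holomorphic nondegeneracy}

In this section we bound the number of plaques in a generic leaf, prove the two main theorems, and discuss their hypotheses.

\subsection{Polynomial growth}\label{sec:polynomial}

The manifold $O$ need not be compact, and $\alpha$ may be unbounded. Definability takes the place of compactness in the following count.

\begin{proposition}\label{prop:polynomial}
Let $M$ be of finite type at every point, with $\ell\geq1$. For a plaque $P_0\subset O$ there are constants $C,b$ such that $\#\cP_R\leq C(R+2)^b$ for all $R$.
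\end{proposition}

\begin{proof}
By (D1), partition $O$ into finitely many $C^2$ cells $K$, each contained in or disjoint from every $U_i$. Choose a point $x_K$ in each cell. Let $h\colon O\to\CC^r$ be the function whose restriction to $K$ is the primitive of $\alpha|_K$ vanishing at $x_K$. It need not be continuous, but it is definable by (D4). By (D2), so is the set
\[
S=\{h(y)-h(x)\mid x,y\in O\text{ lie on a common plaque}\}.
\]

Let $x\in K$ and $y\in K'$ lie on a common plaque. Join $x_K$ to $x$ in $K$, then $x$ to $y$ in the plaque, and then $y$ to $x_{K'}$ in $K'$. The integral of $\alpha$ along this path is $h(x)-h(y)$. Since $\alpha$ is closed, the integral depends only on the homotopy class of the path from $x_K$ to $x_{K'}$ in $O$, and there are countably many such classes. So $S$ is countable, and by (D1) it is finite. Put $b=\#S$.

Fix $x_0\in P_0$. If $y$ lies on a plaque in $\cP_R$, then $h(y)-h(x_0)$ is a sum of at most $R+1$ elements of $S$. Hence $h$ takes at most $(R+2)^b$ values on the union of these plaques.

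It remains to bound the number of plaques which meet a single fiber $h^{-1}(c)$. By (D2), the number of components of $h^{-1}(c)\cap K$ is bounded independently of $c$. The form $\alpha$ vanishes along piecewise $C^1$ paths in such a component, so these paths are tangent to the leaves. Thus, if $K\subset U_i$, each component lies in a single plaque of $U_i$. There are finitely many pairs $(K,i)$, so the number of plaques meeting $h^{-1}(c)$ is bounded independently of $c$.
\end{proof}

Propositions \ref{prop:exponential} and \ref{prop:polynomial} contradict each other. So $\ell\geq1$ is impossible when $M$ is everywhere of finite type, and we have proved the following.

\begin{theorem}\label{thm:generic}
A compact real analytic generic submanifold of $\CP^n$ of positive codimension which is of finite type at every point is holomorphically nondegenerate.
\end{theorem}

\subsection{Hypersurfaces and invariant sets of foliations}\label{sec:hypersurfaces}

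For hypersurfaces, the finite type assumption costs nothing. The local part of the next argument is standard.

\begin{lemma}\label{lem:type}
A compact connected real analytic hypersurface $M\subset\CP^n$, $n\geq2$, is either Levi-flat or of finite type at every point.
\end{lemma}

\begin{proof}
Assume that $M$ is not Levi-flat, and let $\Sigma$ be the closed real analytic set of points of infinite type. By Nagano's theorem, $p\in\Sigma$ if and only if $M$ contains a germ of a complex hypersurface through $p$. Such a germ is that of the Segre variety $Q_p=\{Z\mid\rho(Z,\bar p)=0\}$, see \cite{BER}.

Take coordinates $(z,w)\in\CC^{n-1}\times\CC$ centered at a point of $\Sigma$, in which the $Q_p$ for $p$ near $0$ are graphs over a fixed ball in the $z$ variables. For $p\in\Sigma$ near $0$, the whole graph $Q_p$ lies in $M$ by analyticity, and hence in $\Sigma$. It is therefore the Segre variety of the point where it meets the real analytic arc $\gamma=M\cap\{z=0\}$. If $\Sigma$ contained a neighborhood of $0$ in $\gamma$, these graphs would fill an open subset of $M$, and $M$ would be Levi-flat. So $0$ is isolated in $\Sigma\cap\gamma$, and $\Sigma=Q_0$ near $0$.

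Thus $\Sigma$, if nonempty, is a smooth compact complex hypersurface of $\CP^n$. Its normal bundle is ample and equals $E|_\Sigma$, contrary to \eqref{eq:c1}.
\end{proof}

A hypersurface is \emph{invariant} under a singular holomorphic foliation if the foliation is tangent to it at all of its regular points lying on the hypersurface.

\begin{theorem}\label{thm:hypersurface}
For $n\geq3$, every compact real analytic hypersurface $M\subset\CP^n$ is holomorphically nondegenerate. In particular, $M$ is not invariant under any singular holomorphic foliation of positive dimension.
\end{theorem}

\begin{proof}
By \cite{LN}, $\CP^n$ contains no compact real analytic Levi-flat hypersurface for $n\geq3$. Lemma \ref{lem:type} and Theorem \ref{thm:generic} give the first statement. The singular set of a foliation cannot contain $M$. At a regular point of the foliation on an invariant $M$, a nonzero local holomorphic vector field along the leaves would be tangent to $M$, which gives the second.
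\end{proof}

A holomorphically nondegenerate real analytic generic submanifold is finitely nondegenerate outside a proper real analytic subset \cite{BER}. If it is of finite type, its local symmetry algebras are finite-dimensional \cite{Sta,BER98}, as one also sees from Proposition \ref{prop:continuation}. We obtain the following.

\begin{corollary}\label{cor:finite}
Let $M$ be as in Theorem \ref{thm:generic} or Theorem \ref{thm:hypersurface}. Then $M$ is finitely nondegenerate outside a proper real analytic subset, and its algebra of germs of holomorphic infinitesimal symmetries is finite-dimensional at every point.
\end{corollary}

\subsection{Examples and remarks on the hypotheses}\label{sec:examples}

\begin{example}[Cones]
The real algebraic set $|z_1|^2+|z_2|^2=|z_0|^2$ in $\CP^3$ is invariant under the foliation by lines through $[0:0:0:1]$, which is its only singular point. So Theorem \ref{thm:hypersurface} fails if a single singular point is allowed.
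\end{example}

\begin{example}[Flat sphere bundles]
Let $\Gamma\subset\mathrm{SU}(1,1)\subset\mathrm{SU}(2,1)$ be a torsion-free cocompact lattice of $\mathrm{SU}(1,1)$. It acts on the disc $\mathbb D$, and on $\CP^2$ preserving the sphere $S^3$. The quotient $X'=\Gamma\backslash(\mathbb D\times\CP^2)$ is a projective threefold, and
\[
M=\Gamma\backslash(\mathbb D\times S^3)\subset X'
\]
is a compact real analytic hypersurface which is of finite type and holomorphically degenerate. Here $\cS$ is the local system with fiber $\mathfrak{sl}(3,\CC)$ on which $\Gamma$ acts by conjugation, so it is Corollary \ref{cor:constant} that fails. Hence $\CP^n$ cannot be replaced by an arbitrary projective manifold. Embedding $X'$ in a projective space shows that genericity cannot be dropped from Theorem \ref{thm:generic}.
\end{example}

\begin{remark}
Theorem \ref{thm:hypersurface} does not assert that the Levi form of $M$ is nondegenerate somewhere. It says that if the Levi form is everywhere degenerate, then $M$ is uniformly $k$-nondegenerate, for some $k\geq2$, on a dense open set. We do not know whether such compact hypersurfaces exist in $\CP^n$. Our proof also uses real analyticity throughout, and gives no information on hypersurfaces which are only smooth.
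\end{remark}

\end{document}
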